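\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newcommand{\sub}[2]{\bigskip\noindent #1) {\bf #2.}\par\nopagebreak\smallskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\title{Polynomial hull of a deformed $n$-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{polynomial hull, generic submanifold, attached disc, extremal function}
\subjclass[2020]{32E20, 32V40, 32U35}

\begin{document}

\begin{abstract}
We solve in every dimension Bishop's problem on the polynomial hull of a small deformation of the standard torus. The hull is a topological ball, and each of its interior points is the center of a holomorphic disc with boundary in the deformed torus. The same is true near any compact connected generic submanifold invariant by the circle. As a consequence the hull of an arbitrary compact connected generic submanifold is described by meromorphic discs with boundary in it.
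\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth compact connected submanifold of $\C^n$, without boundary. We assume it {\it generic}, that is $T_pM+iT_pM=\C^n$ at each point. Totally real submanifolds of dimension $n$ are the main example. The polynomial hull $\hat M$ contains all the holomorphic discs with boundary in $M$, and one would like to know how much of it they account for. A basic case goes back to Bishop (see \cite{A1}). What becomes of the hull when the standard torus $T^n=(S^1)^n$ is slightly deformed?

\medskip
For $n=2$ the answer dates from 1981. Alexander \cite{A1} showed that the discs follow the deformation. Those lying in the two faces of the bidisc then sweep out two Levi-flat hypersurfaces, and Bedford \cite{Be} proved that these enclose the hull (see also \cite{Fo}). For $n\geq3$ the discs still follow the deformation (Globevnik \cite{Gl}), but this only bounds the hull from below. The leaves in the faces of the polydisc now have dimension at least $2$. They do not survive in general, so the upper bound is lost. To our knowledge the hull has not been described in this case (see \cite{GW} for deformed spheres).

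\medskip
We treat all dimensions, and we replace the torus by any {\it circled} manifold $M_0$, meaning that $e^{i\theta}M_0=M_0$ for all $\theta$. This includes the Shilov boundaries of bounded symmetric domains, and the circle bundles over totally real submanifolds of maximal dimension in projective space.

\begin{theorem}
Let $M_0\subset\C^n$ be a circled compact connected generic submanifold, and let $M$ be sufficiently $C^3$-close to $M_0$. Then $\hat M$ is star-shaped with respect to a ball around $0$, and every interior point of $\hat M$ is the center of a disc attached to $M$. In particular $\hat M$ is homeomorphic to a closed ball of $\C^n$, and it is the closure of the union of the discs attached to $M$.
\end{theorem}

By a {\it disc} we mean a continuous map $f:\overline D\to\C^n$ which is holomorphic in the open unit disc $D$. Its {\it center} is $f(0)$, and it is {\it attached} to $M$ if $f(S^1)\subset M$. For $M$ totally real such a disc is smooth on $\overline D$ \cite{Ch}. Closeness means that $M=\{z: z+\varphi(z)\in M_0\}$ for a smooth map $\varphi:\C^n\to\C^n$ of small $C^3$ norm.

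For $M=M_0$ Drinovec Drnov\v sek and Forstneri\v c \cite{DF} obtained discs with boundary arbitrarily near $M_0$. For $n\geq3$ one cannot go beyond the interior, since the hull of a deformed torus may have points outside the torus through which it contains no analytic disc (\S 3 b)).

\medskip
For a general $M$ there may be no nonconstant attached disc at all, as Alexander's totally real torus \cite{A3} shows. Applied in one more dimension, the theorem says that it is enough to allow poles of arbitrarily small total weight. A {\it meromorphic disc} is a quotient $f=g/b$ of a disc by a finite Blaschke product. Put $J(f)=\sum\log(1/|a|)$, the sum running over the poles $a$ of $f$ counted with their orders. Let $V_M$ be the Siciak extremal function of $M$.

\begin{corollary}
Let $M\subset\C^n$ be any compact connected generic submanifold and $x\in\C^n$. Then $V_M(x)=\inf J(f)$, where $f$ runs over the meromorphic discs with $f(0)=x$ and $f(S^1)\subset M$. In particular $x\in\hat M$ if and only if this infimum is $0$.
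\end{corollary}

For a connected open set in place of $M$ this formula is due to L\'arusson and Sigurdsson \cite{LS}, after Lempert in the convex case.

\medskip
We do not look for barriers. The upper bound for the hull comes from Poletsky's discs \cite{Po}, whose boundaries are near $M$ on most of the circle, and the work consists in attaching them exactly. We first bring such a disc $\gamma$ to a position where each boundary point $\gamma(\zeta)$ is the center of a flexible attached disc $F_\zeta$. The loop $F_\zeta(\zeta^N)$ lies in $M$ and is almost holomorphic for large $N$. This substitution is classical (see \cite{FG}, \cite{Po}). What has to be added is a correction of the error which is uniform in $N$. We get it by solving a Bishop equation on the 2-torus of the variables $(\zeta,\eta)$, and only afterwards putting $\eta=\zeta^N$.

\medskip
On $T^n$ itself no correction is needed. If $\gamma$ is a polynomial disc in the open polydisc, one takes for the components of $F_\zeta$ the automorphisms of $D$ centered at the $\gamma_j(\zeta)$. The loop has components
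$$\frac{\zeta^N+\gamma_j(\zeta)}{1+\zeta^N\overline{\gamma_j(\zeta)}},\qquad\zeta\in S^1,$$
and for $N>\deg\gamma$ these are Blaschke products with value $\gamma_j(0)$ at the origin.

\medskip
The tools are set up in \S 1 and the theorem is proved in \S 2. The corollary and two complements on tori are in \S 3.

\section{Background}

Throughout this section $M$ is a smooth compact generic submanifold of $\C^n$. The circle carries its probability measure. The letter $C$ denotes constants which may change from line to line.

\sub{a}{Polynomial hull}

For $K$ compact, $x\in\hat K$ means that no polynomial is larger in modulus at $x$ than its maximum on $K$. Taking hulls commutes with complex affine automorphisms.

\step{Extremal function} Define $V_K(x)$ as the least $V\in[0,+\infty]$ such that $|P(x)|\leq e^{kV}\max_K|P|$ for all $k\geq1$ and all polynomials $P$ of degree at most $k$. Then $\hat K=\{V_K=0\}$.

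\step{Poletsky discs} We use the following theorem (\cite{Po}, see also \cite[Theorem 2.1]{DF}).

{\it Let $K$ be a compact subset of an open ball $B$, $x\in\hat K$ and $\epsilon>0$. There is a disc $g:\overline D\to B$ with center $x$ such that the set $\{\zeta\in S^1:\operatorname{dist}(g(\zeta),K)\geq\epsilon\}$ has measure less than $\epsilon$.}

Replacing $g(\zeta)$ by $g(\rho\zeta)$ with $\rho$ close to $1$, we may take $g$ smooth on $\overline D$.

\sub{b}{Bishop equation}

We need a global form of the equation of \cite{Bi}, in which $M$ is written as a graph along a whole map.

\step{Sobolev space} Let $X$ be $S^1$ or $T^2$. Denote by $W=W(X)$ the space of (vector valued) functions with two derivatives in $L^2$, and by $\|\cdot\|$ its norm. The following facts are standard (see \cite[Chapter 13]{Ta}). The space $W$ is a Banach algebra, it is preserved by the diffeomorphisms of $X$, and its elements have absolutely convergent Fourier series. If $\Phi$ is smooth then $g\mapsto\Phi\circ g$ is a smooth map of $W$, whose differential is the multiplication by $d\Phi\circ g$. On bounded sets of $W$ we have $\|\Phi\circ g\|\leq C\|\Phi\|_{C^2}$.

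On $S^1$ the Fourier series of the first derivative also converges absolutely. So a disc $f$ with boundary values in $W$ satisfies
\begin{equation}\label{lip}
|f(s)-f(1)|\leq C(1-s)\|f\|,\qquad 0\leq s\leq1.
\end{equation}

\step{Frames} Put $m=2n$. A {\it frame} at $p\in M$ is a complex linear map $A:\C^m\to\C^n$ such that $A(\R^m)=T_pM$. It is onto, because $M$ is generic. The pairs $(p,A)$ form a manifold. Projecting orthogonally the standard real basis of $\C^n$ on $T_pM$ gives the columns of a frame $A_p$, which is smooth in $p$.

Given a frame, the map $v\mapsto iAv$ from $\R^m$ to $\C^n/T_pM$ is onto. Let $N(p,A)\subset\R^m$ be the orthogonal complement of its kernel, so that $\C^n=T_pM\oplus iA\,N(p,A)$. By the implicit function theorem, for small $(u,e)\in\R^m\times\C^n$ there is a unique small $v=h(p,A,u,e)$ in $N(p,A)$ such that
\begin{equation}\label{graph}
p+e+A(u+iv)\in M.
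\end{equation}
The function $h$ is smooth in all its variables. It vanishes at $(u,e)=0$, and so does $\partial_uh$ since $Au$ is tangent to $M$.

\step{Estimate} Let $(f,A)$ be a map of class $W$ from $X$ to the manifold of frames. For $u,e\in W$ small write $h(u,e)$ for the function $h(f,A,u,e)$ on $X$. Then $h(0,0)=0$, and if $u,u',e,e'$ have norm at most $r$ (small) we have
\begin{equation}\label{est}
\|h(u,e)-h(u',e')\|\leq C\big(r\|u-u'\|+\|e-e'\|\big).
\end{equation}
Indeed $\partial_eh$ is bounded in $W$. By Taylor's formula $\partial_uh$ is a linear combination of the components of $(u,e)$ with smooth coefficients, so its norm is at most $Cr$. For the same reason \eqref{est} holds at each point of $X$, with absolute values in place of the three norms. The constant $C$ and the admissible size of $r$ depend only on a bound for the norm of $(f,A)$ and on a compact set of frames containing its values.

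\sub{c}{Free discs}

A {\it free disc} is a disc $F$ attached to $M$, together with a matrix valued disc $A$ such that $A(0)=0$ and $A(\eta)$ is a frame at $F(\eta)$ for each $\eta\in S^1$. We require the boundary values of $F$ and $A$ to be in $W$. A family of free discs is {\it smooth} if $(F,A)$ is a smooth function of the parameters with values in $W$.

So the infinitesimal deformations of $F$ which fix its center move each boundary point in all the directions of $M$. The notion is modeled on very free rational curves (see \cite{Ko}).

\step{Change of center} The origin plays no special role. For $0\leq s<1$ the map
\begin{equation}\label{center}
(\eta-s)(1-s\eta)\,\eta^{-1}A(\eta)
\end{equation}
is holomorphic and vanishes at $s$. On $S^1$ it equals $|\eta-s|^2A(\eta)$, which is still a frame at $F(\eta)$.

\section{Proof of the theorem}

Let $M_0$ be circled, compact, connected and generic, and $M=\{z:z+\varphi(z)\in M_0\}$. For small $\varphi$ the map $z+\varphi(z)$ is a diffeomorphism of $\C^n$, and $M$ is again compact, connected and generic.

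\step{Sketch} The radial discs $\eta\mapsto\eta p$ are attached to $M_0$ and free. In a) we deform them into free discs attached to $M$ which cover a neighborhood of the cone $\{sq: q\in M,\ 0\leq s<1\}$. The size of $\varphi$ must not depend on $s$, which requires some care as $s\to1$. This already gives the shape of the hull. In b) we push the whole boundary of a Poletsky disc into this neighborhood, and we glue to it the resulting loop of free discs.

\sub{a}{Discs along the cone}

We prove the following.

\smallskip
{\it There is $c>0$, depending only on $M_0$, with the following property. If $\|\varphi\|_{C^3}$ is small enough, there is a smooth family of free discs $F_{q,s,z}$ attached to $M$, defined for $q\in M$, $0\leq s<1$ and $|z-sq|<c(1-s)$, such that $F_{q,s,z}(s)=z$.}

\smallskip
We take $\|\varphi\|_{C^3}\leq r^2$, where $r$ is small and will be decreased finitely many times. In this part the constants $C$ depend only on $M_0$.

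\step{Deforming the radial discs} Let $q\in M$ and $p=q+\varphi(q)\in M_0$. As $M_0$ is circled, $\eta A_p$ is a frame of $M_0$ at $\eta p$ for $\eta\in S^1$. We use the function $h$ of $M_0$ along $(\eta p,\eta A_p)$. The estimate \eqref{est} is uniform in $p$.

For $v\in W(S^1)$ with values in $\R^m$, let $Hv$ be the disc whose imaginary part on $S^1$ is $v$ and whose real part vanishes at $1$. The operator $H$ is bounded on $W$. Our parameter is a trigonometric polynomial $\sigma:S^1\to\R^m$ of degree at most $1$. Put
$$w=\sigma+Hv,\qquad F=\eta\,(q+A_pw),\qquad e=\eta\,(q-p)+\varphi(F).$$
Since $\eta\sigma$ is a polynomial in $\eta$, the map $F$ is a disc. We have $F+\varphi(F)=\eta p+e+\eta A_pw$ and $\Im w=v$ on $S^1$. So by \eqref{graph} the disc $F$ is attached to $M$ as soon as
\begin{equation}\label{bishop}
v=h(\Re w,e).
\end{equation}

Let $\|\sigma\|<r$ and $\|v\|\leq r$. Then $\|e\|\leq Cr^2$, and $e$ is $Cr^2$-Lipschitz as a function of $w$. This is where three derivatives of $\varphi$ are used. By \eqref{est} the right side of \eqref{bishop} is $Cr$-Lipschitz in $(\sigma,v)$, and its norm is at most $Cr^2$. Hence it is a contraction of the ball $\|v\|\leq r$. Its fixed point $v_\sigma$ satisfies
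\begin{equation}\label{vnorm}
\|v_0\|\leq Cr^2,\qquad\|v_\sigma-v_{\sigma'}\|\leq Cr\|\sigma-\sigma'\|.
\end{equation}
It is smooth in $(q,\sigma)$ by the implicit function theorem. Call $F_{q,\sigma}$ the corresponding attached disc.

\step{Freeness} Let $(\varepsilon_j)$ be the standard basis of $\R^m$, seen as constant trigonometric polynomials. Differentiate $F_{q,\sigma}$ with respect to $\sigma$ in the direction $\varepsilon_j$. We get
$$\xi_j=\eta A_p(\varepsilon_j+H\partial_jv_\sigma).$$
These discs vanish at $0$ and depend smoothly on $(q,\sigma)$. On $S^1$ they are tangent to $M$, since all the $F_{q,\sigma}$ are attached. By \eqref{vnorm} they are within $Cr$ of the vectors $\eta A_p\varepsilon_j$, whose real rank is $\dim M$. So they span the tangent space of $M$, and they are the columns of a matrix which makes $F_{q,\sigma}$ free.

\step{The point $1$} There we have better estimates than \eqref{vnorm}, namely
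\begin{equation}\label{vone}
v_0(1)=0,\qquad|v_\sigma(1)-v_{\sigma'}(1)|\leq Cr\,|\sigma(1)-\sigma'(1)|.
\end{equation}
Indeed $w(1)=\sigma(1)+iv(1)$ and $e(1)=\varphi(q+A_pw(1))-\varphi(q)$. Evaluate \eqref{bishop} at $1$ and use the pointwise form of \eqref{est}. This gives $|v_0(1)|\leq Cr^2|v_0(1)|$ and
$$|v_\sigma(1)-v_{\sigma'}(1)|\leq Cr\,|\sigma(1)-\sigma'(1)|+Cr^2|v_\sigma(1)-v_{\sigma'}(1)|,$$
whence \eqref{vone}.

\step{Prescribing the value at $s$} Fix $s\in[0,1)$. For $a\in\C^m$ take
$$\sigma=(1-s)\Re a+a(\bar\eta-1)+\bar a(\eta-1).$$
We have $\|\sigma\|<r$ for $|a|\leq r'$, where $r'$ is a fixed multiple of $r$. Note that $\sigma(1)=(1-s)\Re a$. The polynomial $\eta\sigma$ is $(1-s)\eta\Re a+(1-\eta)(a-\bar a\eta)$. Its value at $s$ is $(1-s)L(a)$, where
$$L(a)=\Re a+i(1+s)\Im a.$$
Therefore
$$F_{q,\sigma}(s)=sq+(1-s)A_p\big(L(a)+R(a)\big),$$
with
$$R(a)=\frac{s\,Hv_\sigma(s)}{1-s}=s\,\frac{Hv_\sigma(s)-Hv_\sigma(1)}{1-s}+is\,\frac{v_\sigma(1)}{1-s}.$$
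The first term is controlled by \eqref{lip} and \eqref{vnorm}. The second is controlled by \eqref{vone}, thanks to the factor $1-s$ in $\sigma(1)$. We obtain, uniformly in $s$,
$$|R(0)|\leq Cr^2,\qquad|R(a)-R(a')|\leq Cr|a-a'|.$$

Now $L^{-1}$ has norm at most $1$. So for $|b|\leq r'/2$ the map $a\mapsto L^{-1}(b-R(a))$ is a contraction of the ball $|a|\leq r'$ into its interior. Its fixed point solves $L(a)+R(a)=b$ and is smooth in $(q,s,b)$. Finally let $A_p^+=A_p^*(A_pA_p^*)^{-1}$, a smooth and bounded right inverse of $A_p$, and choose
$$b=A_p^+\Big(\frac{z-sq}{1-s}\Big).$$
This is allowed for $|z-sq|<c(1-s)$ with $c=r'/C$. Then $F_{q,\sigma}(s)=z$, and our family is constructed.

\step{Shape of the hull} Let $|y|<c$ and $0<s<1$. The discs above show that $sM+(1-s)y\subset\hat M$. Taking hulls we get
$$s\hat M+(1-s)y\subset\hat M.$$
So $\hat M$ is star-shaped with respect to the ball of radius $c$. Its gauge $\mu(z)=\inf\{t>0:z\in t\hat M\}$ then satisfies $\mu(z+z')\leq\mu(z)+|z'|/c$. It is Lipschitz, positively homogeneous, and positive away from $0$. Hence $\hat M=\{\mu\leq1\}$ is radially homeomorphic to a closed ball, and its interior $\{\mu<1\}$ is the union of the $t\hat M$ for $0<t<1$.

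As this also applies to $M_0$, we see in passing that the hull is stable. Each of $\hat M$ and $\hat M_0$ is contained in the dilate of the other by the factor $1+\sup|\varphi|/c$.

\sub{b}{Interior of the hull}

Fix $x\in\hat M$ and $0<t<1$. We have to find a disc attached to $M$ with center $tx$.

\step{Pushing a Poletsky disc to the cone} {\it There are a smooth disc $\gamma$ with center $tx$ and smooth maps $q:S^1\to M$, $s:S^1\to[0,1)$ such that $|\gamma-sq|<c(1-s)$ on $S^1$.}

\smallskip
We multiply a Poletsky disc by a function which is almost real, and which is small where the disc is far from $M$. Let $M$ lie in the open ball of radius $\rho\geq1$ around $0$. Fix $t'\in(t,1)$ and put $\kappa=t'/t-1$. Choose $\delta\in(0,1)$ with $3\delta\rho<c(1-t')$, and then $\ell>1$ with $\kappa\ell^\delta>1/\delta$. Take $\epsilon<\min(\delta,1/\ell)$ so small that the nearest point projection onto $M$ is defined and smooth at distance less than $\epsilon$.

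Let $g$ be a smooth Poletsky disc in the ball, with center $x$ (see \S 1 a)). The closed set $E\subset S^1$ where $\operatorname{dist}(g,M)\geq\epsilon$ has measure less than $1/\ell$. So there is a smooth positive function on $S^1$, of mean $1$, which is at least $\ell$ on $E$. It is the real part of a smooth holomorphic function $\psi$ with $\psi(0)=1$. Put
$$\lambda=\frac{t'}{1+\kappa\psi^\delta},\qquad\gamma=\lambda g,\qquad s=|\lambda|.$$
Then $\gamma(0)=tx$. As $|\arg\psi^\delta|\leq\delta\pi/2$, we have $0<s\leq t'$ and $|\lambda-s|\leq2\delta$ everywhere, and $s<\delta$ on $E$.

The compact set $\{s\geq\delta\}\subset S^1$ is disjoint from $E$. Near it define $q$ as the projection of $g$ on $M$. Since $M$ is connected, there is a smooth loop $q:S^1\to M$ which agrees with this projection on $\{s\geq\delta\}$. On this set $|\gamma-sq|\leq2\delta\rho+\epsilon$, and elsewhere $|\gamma-sq|\leq2\delta\rho$. Both bounds are less than $c(1-t')\leq c(1-s)$.

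\step{Passing to the 2-torus} By a) we have a smooth loop of free discs $F_\zeta=F_{q(\zeta),s(\zeta),\gamma(\zeta)}$, $\zeta\in S^1$, with $F_\zeta(s(\zeta))=\gamma(\zeta)$. Modify their frames by \eqref{center} so that they vanish at $s(\zeta)$. Discs and frames are then functions of class $W$ of $(\zeta,\eta)\in T^2$. Compose them with the diffeomorphism
$$(\zeta,\eta)\mapsto\Big(\zeta,\frac{\eta+s(\zeta)}{1+s(\zeta)\eta}\Big).$$
We get a map $(f,A)$ of class $W$ from $T^2$ to the frames of $M$. For each $\zeta$ it extends holomorphically in $\eta$, with $f(\zeta,0)=\gamma(\zeta)$ and $A(\zeta,0)=0$.

Expand in the monomials $\zeta^j\eta^k$. The spectrum of $A$ lies in $\{k\geq1\}$. Because $\gamma$ is holomorphic, the spectrum of $f-tx$ lies in $\{k\geq1\}\cup\{k=0,\ j\geq1\}$. Let $f_N$ and $A_N$ be obtained by keeping only the terms with $|j|<N$. Then the spectra of $f_N-tx$ and of $A_N$ lie in the open half-plane $\{j+Nk>0\}$, and
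$$\delta_N=\|f_N-f\|+\|A_N-A\|\longrightarrow0\qquad\text{as }N\to\infty.$$

\step{Gluing} It remains to bring $f_N$ back into $M$ without losing this property of the spectrum. Let $H_N$ be the Fourier multiplier $i(1+\operatorname{sgn}(j+Nk))$ on $T^2$, with $\operatorname{sgn}0=0$. It is the usual conjugation operator for a half-plane of frequencies (compare \cite{HL}). For real $v$ we have $\Im H_Nv=v$, and the spectrum of $H_Nv$ lies in $\{j+Nk\geq0\}$. The norm of $H_N$ on $W$ is at most $2$, {\it whatever $N$}.

We now use the function $h$ of $M$ along $(f,A)$. Constants may depend on $(f,A)$ but not on $N$. For $v\in W(T^2)$ with values in $\R^m$ put
$$w=H_Nv,\qquad e=f_N-f+(A_N-A)w,$$
and consider the equation $v=h(\Re w,e)$. Take a new small radius $r$, and $N$ so large that $\delta_N\leq r^2$. On the ball $\|v\|\leq r$ we have $\|e\|\leq Cr^2$, and $e$ is $Cr^2$-Lipschitz in $v$. By \eqref{est} the map $v\mapsto h(\Re w,e)$ is $Cr$-Lipschitz, with values of norm at most $Cr^2$. For $r$ small it has a fixed point. By \eqref{graph} the map
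$$G=f+e+Aw=f_N+A_Nw$$
sends $T^2$ into $M$.

The spectrum of $A_Nw$ lies in $\{j+Nk>0\}$. Hence
$$G(\zeta,\zeta^N)=tx+\sum_{j+Nk>0}G_{jk}\,\zeta^{j+Nk},$$
and the series converges absolutely. It defines a disc attached to $M$ with center $tx$. The theorem is proved. \qed

\section{Complements}

\sub{a}{Proof of the corollary}

Here $M$ is any compact connected generic submanifold of $\C^n$.

\step{Lower bound} Let $f$ be a meromorphic disc with $f(0)=x$ and $f(S^1)\subset M$, and let $b$ be the Blaschke product of its poles. Then $|b(0)|=e^{-J(f)}$. If $\deg P\leq k$ the function $b^kP(f)$ is holomorphic, and the maximum principle gives $|P(x)|\leq e^{kJ(f)}\max_M|P|$. So $V_M(x)\leq J(f)$.

\step{Upper bound} As in \cite{HaL} and \cite{DF} we lift $M$ to a circled set,
$$M_0=\{(\lambda,\lambda p):|\lambda|=1,\ p\in M\}\subset\C^{n+1}.$$
It is the image of $S^1\times M$ by an automorphism of $\C^*\times\C^n$, so it is compact, connected and generic. The theorem applies to it with $\varphi=0$.

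We may assume $V_M(x)$ finite. Let $t>0$ be such that $\theta=te^{V_M(x)}<1$. If $Q$ is a homogeneous polynomial of degree $k$ on $\C^{n+1}$, then $|Q(t,tx)|\leq\theta^k\max_{M_0}|Q|$. For an arbitrary polynomial $Q$, each homogeneous part is bounded on $M_0$ by $\max_{M_0}|Q|$, as one sees by averaging over the circle. Hence $|Q(t,tx)|\leq(1-\theta)^{-1}\max_{M_0}|Q|$. Applying this to the powers of $Q$ we get $(t,tx)\in\hat M_0$. As $t$ can be slightly increased, this point is interior.

So $(t,tx)$ is the center of a disc $(b,g)$ attached to $M_0$. Since $|b|=1$ on $S^1$, the function $b$ is a finite Blaschke product. The meromorphic disc $f=g/b$ has center $x$ and boundary in $M$, and $J(f)\leq-\log|b(0)|=-\log t$. We conclude by letting $t$ tend to $e^{-V_M(x)}$. \qed

\sub{b}{Boundary points without discs}

{\it For $n\geq3$ there are tori $M$, arbitrarily $C^\infty$-close to $T^n$, and points $x\in\hat M\setminus M$ such that every holomorphic map $D\to\hat M$ with center $x$ is constant.}

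\smallskip
Alexander \cite{A2} constructed a compact set $K\subset T^2$ with $\hat K\neq K$, such that $\hat K$ contains no nonconstant holomorphic disc. Take a smooth function $\chi\geq0$ on $T^2$ which vanishes exactly on $K$, and for small $\epsilon>0$ put
$$M=\{|z_3|=1-\epsilon\chi(z_1,z_2),\ \ |z_j|=1\text{ for }j\neq3\}.$$
It contains $K\times\{(1,\dots,1)\}$. So for $a\in\hat K\setminus K$ the point $x=(a,1,\dots,1)$ is in $\hat M\setminus M$.

Let $f:D\to\hat M$ be holomorphic with $f(0)=x$. By the maximum principle $f_j\equiv1$ for $j\geq3$. Testing with the polynomials $P(z_1,z_2)z_3^k$ and letting $k\to\infty$, we see that $(f_1,f_2)$ takes its values in $\hat K$. Hence $f$ is constant.

In particular no compact family of discs fills this hull.

\sub{c}{Lipschitz tori}

For tori the density of attached discs holds with an explicit bound on the deformation, and without smoothness. Below, products, moduli and exponentials are taken componentwise.

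\smallskip
{\it Let $\chi:T^n\to\R^n$ be $k$-Lipschitz for the flat metric, with $k<1$, and let $M=\{\omega e^{\chi(\omega)}:\omega\in T^n\}$. Then the centers of the discs attached to $M$ are dense in $\hat M$.}

\step{Discs} Write $\tilde u$ for the harmonic conjugate of mean zero, so that $\|\tilde u\|_2\leq\|u\|_2$. Let $B$ be an $n$-tuple of finite Blaschke products. The map $\Phi(u)=\chi(Be^{i\tilde u})$ is a $k$-contraction of $L^2(S^1,\R^n)$, as in Theodorsen's method for conformal maps. Let $u$ be its fixed point. Comparing $u$ with its rotations gives $(1-k)\|u(e^{i\tau}\cdot)-u\|_2\leq C|\tau|$, with $C$ depending on $B$. So $u$ and $\tilde u$ have a derivative in $L^2$ and are continuous. Then $f=Be^{u+i\tilde u}$ is a disc attached to $M$.

\step{Density} Let $x\in\hat M$, and let $g$ be a Poletsky disc with center $x$ and parameter $\epsilon$, in a fixed ball. Fix $\ell>\max|\chi|$. Put $v_j=\max(\log|g_j|,-\ell)$ on $S^1$, and $S=ge^{-(v+i\tilde v)}$. The $S_j$ are holomorphic and bounded by $1$. For small $\epsilon$, outside a set of measure less than $\epsilon$, we have $|S_j|=1$ and $|v-\chi(Se^{i\tilde v})|\leq C\epsilon$.

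By Carath\'eodory's theorem (see \cite[Theorem I.2.1]{Ga}) each $S_j$ is a locally uniform limit of finite Blaschke products $B_j$. They converge weakly in $L^2(S^1)$, so $\|B_j-S_j\|_2^2$ tends to $1-\|S_j\|_2^2<\epsilon$. Choose $B$ with $\|B_j-S_j\|_2^2<\epsilon$ for all $j$, and let $\Phi$, $u$, $f$ be as above.

Let now $\epsilon\to0$. The function $\Phi(v)-v$ is uniformly bounded and tends to $0$ in measure. Hence $\|u-v\|_2\leq(1-k)^{-1}\|\Phi(v)-v\|_2$ tends to $0$, and so does $\|\tilde u-\tilde v\|_2$. Therefore $f-g$ tends to $0$ in measure on $S^1$. As it is uniformly bounded, $f(0)$ tends to $x$.

\end{document}
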